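\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{A Macdonald-Mehta inequality for\\ real hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Macdonald-Mehta-Opdam identity evaluates the Gaussian integral of a
power of the discriminant of a finite Coxeter group. Macdonald \cite{M}
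conjectured it, Opdam \cite{O1,O2} established it (with the help of a
computation by Garvan for $H_3$ and $H_4$), and Etingof \cite{E} found a
proof which avoids the classification.

In this note we remove the group from the statement. We show that the
identity is the case of equality in an inequality which holds for every
finite arrangement of affine hyperplanes in a Euclidean space, with
arbitrary positive exponents. The role of the degrees of the group is
taken over by the magnitude of the metric space of chambers. Equality
holds exactly for reflection arrangements with invariant exponents. The
proof rests on a shift of contour and the maximum principle. It uses
neither Dunkl operators nor the identity itself, which comes out as a
special case.

\section{Preliminaries}

\subsection{Arrangements}

Let $V$ be a Euclidean space of dimension $r$. We extend its inner product
$(\,,)$ bilinearly to the complexification, and write
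$d\mu=(2\pi)^{-r/2}e^{-(x,x)/2}dx$. Let $\A$ be a finite nonempty set of
affine hyperplanes in $V$. For $H\in\A$ choose an equation
$$
\ell_H(x)=(\alpha_H,x)-c_H,\qquad (\alpha_H,\alpha_H)=2,
$$
and a real weight $k_H>0$. Put
$$
N=\sum_{H\in\A}k_H,\qquad
f(x)=e^{-(x,x)/2}\prod_{H\in\A}|\ell_H(x)|^{2k_H}.
$$
The arrangement is {\em central} if all $c_H$ vanish. Let $\Ch$ be the set
of open chambers of $\A$, and let $\eps_H(C)$ be the sign of $\ell_H$ on
$C$. For $C,D\in\Ch$ let $d(C,D)$ be the sum of the weights of the
hyperplanes separating $C$ from $D$.

\begin{definition}
The pair $(\A,k)$ is {\em of Coxeter type} if $\A$ is the set of mirrors of
a finite reflection group $W\subset O(V)$ and the weights are
$W$-invariant.
\end{definition}

\subsection{Magnitude}

For $t\in\C$ consider the Varchenko matrix \cite{V}
$$
Z(t)=\bigl(e^{-2\pi t\,d(C,D)}\bigr)_{C,D\in\Ch}.
$$
Let $\one\in\C^{\Ch}$ be the vector with all entries $1$. The number
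$$
M(t)=\one^TZ(t)^{-1}\one
$$
is the {\em magnitude} of the metric space $(\Ch,2\pi t\,d)$ in the sense of
Leinster \cite{L}. For central arrangements with equal weights it was
studied by Koizumi and Liu \cite{KL}, who showed that it depends only on
the intersection lattice. We need only the following standard facts.

\begin{proposition}\label{mag}
Let $t>0$. Then $Z(t)$ is positive definite, and for $v\in\C^{\Ch}$
\begin{equation}\label{cs}
\Bigl|\sum_Cv_C\Bigr|^2\le M(t)\,v^*Z(t)v,
\end{equation}
with equality iff $Z(t)v\in\C\one$. Moreover,
\begin{equation}\label{bounds}
\frac{2}{1+e^{-2\pi Nt}}\le M(t)\le\prod_{H\in\A}\frac{2}{1+e^{-2\pi k_Ht}}.
\end{equation}
In particular, $\log M$ is positive, continuous and bounded on
$(0,\infty)$, and $\log M(t)=\pi Nt+O(t^2)$ as $t\to0$.
\end{proposition}

\begin{proof}
Label the chambers by their sign vectors. Then $Z(t)$ is a principal
submatrix of the positive definite matrix
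$\bigotimes_H\left(\begin{smallmatrix}1&q_H\\q_H&1\end{smallmatrix}\right)$,
where $q_H=e^{-2\pi k_Ht}$. Inequality (\ref{cs}) is the Cauchy-Schwarz
inequality for the form $Z(t)$ and the vectors $v$, $Z(t)^{-1}\one$. Thus
$M(t)$ is the maximum of $|\sum v_C|^2/v^*Z(t)v$. The same maximum for the
whole tensor product is the upper bound in (\ref{bounds}). The two ends of
a generic line lie in chambers at distance $N$ from each other, and the
indicator vector of this pair gives the lower bound.
\end{proof}

Suppose now that $\A$ is central and all $k_H=1$. Then
$M(t)=m(e^{-2\pi t})$ for a real rational function $m$, with $m(0)=|\Ch|$
and $m(1)=1$. Since $d(C,-D)=N-d(C,D)$, we have $m(1/q)=q^Nm(q)$. So by
Proposition \ref{mag}, $m$ has no zeros or poles on $[0,\infty)$, and there
is a unique finite factorization
\begin{equation}\label{fact}
m(q)=\prod_\theta
\left(\frac{1-e^{2\pi i\theta}}{1-qe^{2\pi i\theta}}\right)^{\nu_\theta},
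\qquad 0<\re\theta<1,\quad \nu_\theta\in\mathbb Z.
\end{equation}
Here $\sum\nu_\theta=N$ and $\nu_{1-\theta}=\nu_{\bar\theta}=\nu_\theta$.
Writing $(a)_k=\Gamma(a+k)/\Gamma(a)$, we define
$$
\Gamma_\A(k)=\prod_\theta(\theta)_k^{\nu_\theta}.
$$

\section{The main theorem}

For $s$ in the half-plane $\Pi=\{\re s>0\}$ put
$$
\Phi(s)=\Bigl(\frac{s}{2\pi}\Bigr)^{r/2}\int_V
\Bigl(\frac{f(x)}{\max f}\Bigr)^sdx,\qquad
\Phi_*(s)=\exp\left(\frac1\pi\int_0^\infty\frac{s\log M(t)}{s^2+t^2}\,dt\right).
$$
The function $\Phi_*$ depends only on the weights and the sign vectors of
the chambers. Also put
$$
\delta=\log\max f-\int_0^\infty
\left(\frac{Ne^{-t}}{t}-\frac{\log M(t)}{\pi t^2}\right)dt.
$$

\begin{theorem}\label{main}
Let $\A$ be any finite arrangement of affine hyperplanes, with any positive
weights.

(i) (The Macdonald-Mehta inequality) One has $|\Phi(s)|\le|\Phi_*(s)|$ for
all $s\in\Pi$. In particular,
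$$
(2\pi)^{-r/2}\int_Vf(x)\,dx\ \le\ \max f\cdot
\exp\left(\frac1\pi\int_0^\infty\frac{\log M(t)}{1+t^2}\,dt\right).
$$

(ii) If $(\A,k)$ is of Coxeter type, then $\Phi=\Phi_*$. Otherwise the
inequality in (i) is strict for every $s\in\Pi$.

(iii) One has $\delta\ge0$, with equality iff $(\A,k)$ is of Coxeter type,
and
$$
\Phi(s)\ge\frac{2-\delta s}{2+\delta s}\,\Phi_*(s),\qquad s>0.
$$
\end{theorem}

For central arrangements with equal weights, the bound is a finite product
of Gamma functions.

\begin{corollary}\label{gam}
Let $\A$ be a central arrangement of $N$ hyperplanes, let
$\Delta(x)=\prod_H(\alpha_H,x)$, and let $B$ be the maximum of $\Delta^2$ on
the sphere $(x,x)=2N$. Then $F(k):=\int_V|\Delta|^{2k}d\mu$ satisfies
$$
|F(k)|\le|B^k\,\Gamma_\A(k)|,\qquad \re k\ge0.
$$
If $\A$ is a reflection arrangement, then $F(k)=B^k\Gamma_\A(k)$. Otherwise
the inequality is strict whenever $\re k>0$.
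\end{corollary}

This contains the main theorem of \cite{E}. Indeed, let $\A$ be the
arrangement of a group $W$ with degrees $d_i$. Every row of $Z(t)$ sums to
the Poincar\'e polynomial of $W$ at $q=e^{-2\pi t}$, so
$m(q)=\prod_id_i(1-q)/(1-q^{d_i})$ (\cite{Hu}, Section 3.15). By the Gauss
multiplication formula,
$$
\Gamma_\A(k)=\prod_{i=1}^r\prod_{j=1}^{d_i-1}(j/d_i)_k
=\prod_{i=1}^rd_i^{-kd_i}\,\frac{\Gamma(1+kd_i)}{\Gamma(1+k)}.
$$
We have $\int\log(\alpha_H,x)^2d\mu=-\gamma$, where $\gamma$ is Euler's
constant. Comparing derivatives at $k=0$, we find $B=\prod d_i^{d_i}$.
Hence
$$
F(k)=\prod_{i=1}^r\frac{\Gamma(1+kd_i)}{\Gamma(1+k)},\qquad
\frac{F(k+1)}{F(k)}=|W|\prod_{i=1}^r\prod_{j=1}^{d_i-1}(kd_i+j).
$$
These are the two parts of \cite{E}, Theorem 3.1, since $F(k+1)/F(k)$ is the
contravariant norm of $\Delta$ (\cite{E}, Proposition 4.2). Theorem
\ref{main}(ii) also covers the known evaluations with unequal parameters.

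Let us compare the theorem with earlier results outside the Coxeter case.
Feigin, Halln\"as and Veselov \cite{FHV} evaluated integrals of
Macdonald-Mehta type, over shifted contours, for the special arrangements
which come from Baker-Akhiezer functions and deformed root systems. For
lines in the plane, $m$ is the same as for a dihedral group, and Corollary
\ref{gam} with $k>0$ is the inequality of Saff and Sheil-Small \cite{SS}
for polynomials with all zeros on the unit circle. Finally, replace $M$ by
the upper bound in (\ref{bounds}), and compute the resulting integrals from
the case of one hyperplane. Then $\delta\ge0$ gives
$\max f\ge\prod_H(4k_H/e)^{k_H}$. For central $\A$ this is the real
polarization inequality of Mart\'inez and Ortega-Moreno \cite{MO}, in its
weighted form \cite{GOP,OG}. Part (iii) strictly improves it whenever the
$\alpha_H$ are linearly dependent, because then
$M(\infty)=|\Ch|<2^{|\A|}$.

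As an example, take $N\ge3$ generic planes through the origin of $\R^3$. The
face decomposition formula of \cite{KL} gives
$(1+q^N)m(q)=2+N(N-1)\bigl(\frac{1-q}{1+q}\bigr)^2$. Therefore
$$
F(k)\le\Bigl(\frac{B}{N^N}\Bigr)^k\,
\frac{(1/2)_{Nk}\,(1/2)_k^2}{(\theta)_k\,(1-\theta)_k}\quad(k>0),
\qquad\text{where }\cot^2\pi\theta=\binom N2,\quad 0<\theta<\frac12.
$$

\begin{remark}
We do not claim that the constant in (i) is the best possible within each
combinatorial type which has no realization of Coxeter type. We also do not
know whether $(\Phi(s)/\Phi_*(s))^{1/s}$ is always nondecreasing for $s>0$.
This would improve the factor in (iii) to $e^{-\delta s}$. For lines through
the origin of the plane with equal weights, the monotonicity is Baernstein's
conjecture, proved by Zhang \cite{Z}. For central arrangements with
independent $\alpha_H$, the bound with the factor $e^{-\delta s}$ is the
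Gaussian product inequality of Ouimet and Greaves \cite{OG}.
\end{remark}

\section{Proof of the main theorem}

Put $\phi=\log(f/\max f)$ and $R=\Phi/\Phi_*$. We have $\Phi=\sum_C\Phi_C$,
where
$$
\Phi_C(s)=\Bigl(\frac{s}{2\pi}\Bigr)^{r/2}\int_Ce^{s\phi(x)}dx,\qquad s\in\Pi.
$$
Continue $\phi$ from the chamber $C$ to complex arguments by the formula
$$
\phi_C(z)=-\frac{(z,z)}2+\sum_H2k_H\log\bigl(\eps_H(C)\ell_H(z)\bigr)-\log\max f.
$$
Here and below, logarithms and powers take their principal values. Pick
$\xi\in C$, and define the dual integral
\begin{equation}\label{psi}
\Psi_C(s)=(2\pi)^{-r/2}\int_V\exp\bigl(-s\phi_C(\xi+is^{-1/2}y)\bigr)dy,
\qquad s\in\C\setminus(-\infty,0].
\end{equation}
Since $\im(is^{-1/2})>0$, the argument of each logarithm stays on a
non-horizontal line through a positive real number. The quadratic term
contributes the factor $e^{s(\xi,\xi)/2+is^{1/2}(\xi,y)-(y,y)/2}$. So
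$\Psi_C$ is well defined and holomorphic. For $s>0$ it does not depend on
$\xi$, by Cauchy's theorem in the tube $C+iV$. Hence the same holds for all
$s$.

\begin{proposition}\label{quad}
For $s\in\Pi$ one has $\sum_C\Phi_C(s)\Psi_C(s)=1$.
\end{proposition}

\begin{proof}
We may assume $s>0$. For $x\in C$ take $\xi=x$ in (\ref{psi}) and rescale
$y$. This gives
$$
e^{s\phi(x)}\Psi_C(s)=\Bigl(\frac{s}{2\pi}\Bigr)^{r/2}
\int_Ve^{is(x,y)-s(y,y)/2}g(x,y)\,dy,
$$
where
$$
g(x,y)=\prod_H\Bigl(1+\frac{i(\alpha_H,y)}{\ell_H(x)}\Bigr)^{-2sk_H}.
$$
This expression is the same for all chambers, and $|g|\le1$. Thus the sum in
question is the limit, as $\eta\to0^+$, of the absolutely convergent
integrals
$$
I_\eta=\Bigl(\frac{s}{2\pi}\Bigr)^{r}\int_V\int_V
e^{-s\eta(x,x)/2+is(x,y)-s(y,y)/2}g(x,y)\,dx\,dy.
$$

Fix $y\ne0$, and integrate first along the lines $x=x_0+uy$, $u\in\R$. On
such a line, the factors of $g$ with $(\alpha_H,y)=0$ equal $1$, and the
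others have the form
$$
\Bigl(1+\frac{i}{u-u_H}\Bigr)^{-2sk_H},\qquad u_H\in\R.
$$
For $\im u\ge0$ the number $i/(u-u_H)$ has nonnegative real part. So these
factors are holomorphic and bounded by $1$ in the upper half-plane, and are
continuous up to the real axis away from the points $u_H$. Hence we may
shift $u$ to $u+i/\eta$, that is, $x$ to $x+iy/\eta$. We get
$$
I_\eta=\Bigl(\frac{s}{2\pi}\Bigr)^{r}\int_V\int_V
e^{-s\eta(x,x)/2-s(1+1/\eta)(y,y)/2}\,g(x+iy/\eta,y)\,dx\,dy.
$$
On the new contour $|u-u_H|^{-1}\le\eta$, so $g=1+O(\eta)$ uniformly in $x$
and $y$. Therefore $I_\eta=(1+\eta)^{-r/2}(1+O(\eta))\to1$.
\end{proof}

\begin{proposition}\label{conn}
If $\re s>0$ and $\im s<0$, then
\begin{equation}\label{connf}
\Psi_C(-s)=\sum_De^{-2\pi is\,d(C,D)}\Phi_D(s).
\end{equation}
\end{proposition}

\begin{proof}
Let $s$ tend to a point $\sigma>0$ from the lower half-plane. Then
$\omega=i(-s)^{-1/2}$ tends to $\sigma^{-1/2}$ from the upper half-plane.
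Suppose that $x=\xi+\sigma^{-1/2}y$ lies in the chamber $D$. If $H$
separates $C$ from $D$, then $\eps_H(C)(\alpha_H,y)<0$, so
$\eps_H(C)\ell_H(\xi+\omega y)$ approaches the negative axis from below.
Otherwise it approaches a positive number. Hence
$$
\phi_C(\xi+\omega y)\to\phi(x)-2\pi i\,d(C,D).
$$
In the integral $\Psi_C(-s)$ the exponents $2sk_H$ have positive real part,
so dominated convergence applies. It shows that the difference of the two
sides of (\ref{connf}) tends to $0$. This difference is holomorphic in the
quadrant and has zero boundary values on $(0,\infty)$, so it vanishes by the
reflection principle.
\end{proof}

\begin{remark}
Proposition \ref{conn} extends the contour shift in \cite{E}, Proposition
4.8; see also \cite{Ma} for shifted contours and the Varchenko matrix.
Proposition \ref{quad} is a quadratic period relation of the kind studied by
Cho and Matsumoto \cite{CM}. It can also be obtained by integrating the
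Jacobian identity of Aomoto and Forrester \cite{AF}, whose weights appear in
\cite{MO}. For Coxeter groups and integer parameters it was deduced from the
Macdonald-Mehta-Opdam identity in \cite{FHV}, Section 4.
\end{remark}

\begin{corollary}\label{axis}
The functions $\Phi_C$ continue analytically across $i\R\setminus\{0\}$. For
$t>0$ one has
$$
|\Phi(\pm it)|^2\le M(t),
$$
with equality iff $\Psi_C(it)$ does not depend on $C$.
\end{corollary}

\begin{proof}
The matrix in (\ref{connf}) is $Z(is)$, which is invertible near $s=-it$ by
Proposition \ref{mag}. Solving (\ref{connf}) for the $\Phi_D$ gives the
continuation across $-it$. The relation
$\Phi_C(\bar s)=\overline{\Phi_C(s)}$ gives the continuation across $it$.
Let $v_C=\Phi_C(-it)$. Then $(Z(t)v)_C=\Psi_C(it)$, so by Proposition
\ref{quad},
$$
v^*Z(t)v=\sum_C\Phi_C(it)\Psi_C(it)=1.
$$
Now apply (\ref{cs}).
\end{proof}

\begin{proposition}\label{pl}
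Part (i) of the main theorem holds, that is, $|R|\le1$ on $\Pi$.
\end{proposition}

\begin{proof}
The function $\log|\Phi_*|$ is the Poisson integral of the bounded
continuous function $\frac12\log M(|t|)$. So $|\Phi_*|$ is bounded, is at
least $1$, and extends continuously to the imaginary axis, with
$|\Phi_*(\pm it)|^2=M(t)$.

Let $h=\log^+|R|$ on $\Pi$ and $h=0$ elsewhere. By Corollary \ref{axis}, $h$
is continuous and subharmonic on $\C\setminus\{0\}$. Since $\phi\le0$
everywhere, and $\phi(x)\le-(x,x)/4$ outside a ball, we have
$$
|R(z)|\le|\Phi(z)|\le c_1|z|^{r/2}\bigl(1+(\re z)^{-r/2}\bigr),\qquad z\in\Pi.
$$
Thus $h(z)\le c_2\bigl(1+\log^+|z|+\log(|z|/|\re z|)\bigr)$. The last term
is locally integrable and homogeneous of degree $0$. So, averaging over the
disk $|z-s|\le|s|/2$, we get $h(s)\le c_3(1+\log^+|s|)$.

It follows that for $\eta>0$ the subharmonic function
$h(s)-\eta\re(s^{1/2}+s^{-1/2})$ on $\Pi$ tends to $-\infty$ at $0$ and at
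$\infty$. It is negative on the rest of the boundary. By the maximum
principle it is nonpositive, and letting $\eta\to0$ we get $h=0$.
\end{proof}

Next we describe the two ends of the positive axis. For $s>0$ let $p(s)$ be
the probability vector with entries $p_C(s)=\Phi_C(s)/\Phi(s)$.

\begin{lemma}\label{ends}
(a) As $s\to0^+$, one has $p_C(s)=\mu(\sqrt s\,C)+O(s)$ and
$R(s)=1-\delta s+o(s)$.

(b) As $s\to+\infty$, the vector $p(s)$ has a limit, and $\log R(s)$ stays
bounded.
\end{lemma}

\begin{proof}
(a) The substitution $y=\sqrt s\,x$ gives
$$
\Phi_C(s)=(s^N\max f)^{-s}\int_{\sqrt s\,C}e^{sL_s}d\mu,\qquad
L_s(y)=\sum_H2k_H\log|(\alpha_H,y)-\sqrt s\,c_H|.
$$
By H\"older's inequality, $\int e^{\eta|L_s|}d\mu$ is bounded for
$0\le s\le1$ if $\eta>0$ is small. So $e^{sL_s}=1+sL_s+O(s^2)$ in
$L^1(\mu)$, which proves the first claim. Since
$\int L_sd\mu\to\int L_0d\mu=-\gamma N$, we also get
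$$
s^{-1}\log\Phi(s)=-N(\log s+\gamma)-\log\max f+o(1).
$$
On the other hand,
$\int_0^\infty te^{-t}(s^2+t^2)^{-1}dt=-\log s-\gamma+o(1)$, so
$$
s^{-1}\log\Phi_*(s)=-N(\log s+\gamma)
-\int_0^\infty\frac{Nte^{-t}-\pi^{-1}\log M(t)}{s^2+t^2}\,dt+o(1).
$$
By Proposition \ref{mag} the numerator is bounded and is $O(t^2)$ at $0$.
So we can let $s\to0$ under the integral, and we obtain
$s^{-1}\log R(s)\to-\delta$.

(b) On each chamber, $\phi$ has negative definite Hessian and tends to
$-\infty$ at the boundary and at infinity. So it has a unique maximum there,
which is nondegenerate. By Laplace's method each $\Phi_C(s)$ has a finite
limit, and this limit is positive if $\max_C\phi=0$. It remains to recall
that $\log\Phi_*(s)$ is bounded for $s>0$.
\end{proof}

\begin{proposition}\label{cox}
If $(\A,k)$ is of Coxeter type, then $R=1$.
\end{proposition}

\begin{proof}
The group $W$ is transitive on chambers, so $\Psi_C$ does not depend on $C$.
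Proposition \ref{quad} becomes $\Phi\Psi_C=1$, so $R$ has no zeros in $\Pi$.
Thus $-\log|R|$ is harmonic. It is nonnegative by Proposition \ref{pl}, and
it vanishes on $i\R\setminus\{0\}$ by Corollary \ref{axis}. By the Herglotz
representation it equals $\re(as+b/s)$ with $a,b\ge0$. By Lemma \ref{ends}
it is bounded on $(0,\infty)$, so $a=b=0$. Hence $|R|=1$, and $R=1$ because
$R(1)>0$.
\end{proof}

To finish the proof of (ii), suppose that $|R|=1$ at some point of $\Pi$.
Then $R=1$ by the maximum principle. By Corollary \ref{axis} the functions
$\Psi_C$ agree on the positive imaginary axis, and hence everywhere. Passing
to the boundary in (\ref{connf}), we find that for all $s>0$
\begin{equation}\label{star}
\sum_Dp_D(s)\,e^{-2\pi is\,d(C,D)}\quad\text{does not depend on }C.
\end{equation}
The next three statements deduce from this that $(\A,k)$ is of Coxeter type.

\begin{lemma}\label{vol}
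If (\ref{star}) holds, then $\A$ is central and all chambers have the same
measure $\mu(C)$.
\end{lemma}

\begin{proof}
Let $C,C'$ be chambers separated only by $H$. Then
$d(C,D)-d(C',D)=\pm k_H\eps_H(D)$, with a sign independent of $D$. So the
imaginary part of (\ref{star}) gives $\sum_Dp_D(s)\eps_H(D)=O(s^2)$ as
$s\to0$. By Lemma \ref{ends}(a), both sides of the hyperplane $\sqrt s\,H$
then have measure $\frac12+O(s)$. This forces $c_H=0$.

Let $a(s)=\operatorname{adj}(Z(is))\one$, where $\operatorname{adj}$ denotes
the adjugate matrix, and let $A(s)$ be the sum of the entries of $a(s)$.
Condition (\ref{star}) says that $Z(is)p(s)\in\C\one$. So $a(s)=A(s)p(s)$
whenever $Z(is)$ is invertible, and by continuity for all $s>0$.

The entries of $a(s)$ are finite linear combinations of exponentials
$e^{i\lambda s}$ with real $\lambda$. Hence so are the entries of
$a(s)-A(s)p(\infty)$, where $p(\infty)$ is the limit from Lemma
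\ref{ends}(b). These entries tend to $0$ as $s\to+\infty$, so they vanish
identically on $\C$. Put $s=-it$ and let $t\to+\infty$. Then $Z(is)$ tends
to the identity matrix, and we get $\one=|\Ch|\,p(\infty)$. In particular
$A$ is not identically zero, so $p(s)=p(\infty)$ for all $s>0$. Letting
$s\to0$, we obtain $\mu(C)=1/|\Ch|$.
\end{proof}

Call the intersection $X$ of two distinct hyperplanes of a central
arrangement an {\em axis}. The hyperplanes containing $X$ cut the plane
$X^\perp$ in lines with polar angles $\beta_1<\dots<\beta_n<\beta_1+\pi$,
where $n\ge2$. Let $k_1,\dots,k_n$ be their weights and $K$ the sum of these
weights. Extend the notation by $\beta_{j+n}=\beta_j+\pi$ and $k_{j+n}=k_j$.

\begin{lemma}\label{ang}
If (\ref{star}) holds, then for every axis and every $j$,
\begin{equation}\label{gap}
\beta_{j+1}-\beta_j=\frac{\pi(k_j+k_{j+1})}{2K}.
\end{equation}
\end{lemma}

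\begin{proof}
The real part of (\ref{star}) for $s\to0$ shows that
$\sum_D\mu(D)d(C,D)^2$ does not depend on $C$. Also
$\sum_D\mu(D)d(C,D)=N/2$. Therefore the quantity
$$
\sum_D\mu(D)\bigl(N-2d(C,D)\bigr)^2
=\sum_{H,H'}k_Hk_{H'}\,\eps_H(C)\eps_{H'}(C)\,\rho_{HH'}
$$
does not depend on $C$, where
$$
\rho_{HH'}=\int_V\operatorname{sgn}\ell_H\,\operatorname{sgn}\ell_{H'}\,d\mu
=1-\frac2\pi\,\angle(\alpha_H,\alpha_{H'}).
$$
Fix $H$, and call the regions into which the other hyperplanes cut $H$
{\em panels}. Comparing the two chambers adjacent to a panel $P$, we get
$$
\sum_{H'\ne H}k_{H'}\,\eps_{H'}(P)\,\rho_{HH'}=0.
$$
Now compare two panels which are adjacent along an axis $X\subset H$.
Exactly the terms with $H'\supset X$ change sign, so their sum vanishes. If
$H$ corresponds to the angle $\beta_j$, this says that
$$
T_j:=\sum_{l=j+1}^{j+n-1}k_l\Bigl(\frac\pi2-\beta_l+\beta_j\Bigr)=0.
$$
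Since $T_{j+1}-T_j=K(\beta_{j+1}-\beta_j)-\frac\pi2(k_j+k_{j+1})$, the lemma
follows.
\end{proof}

\begin{proposition}\label{rigid}
If (\ref{star}) holds, then $(\A,k)$ is of Coxeter type.
\end{proposition}

\begin{proof}
Any two walls of a chamber are consecutive among the hyperplanes through
their intersection. By (\ref{gap}), the angle between them which contains
the chamber is at most $\pi/2$. So the inward normals to the walls have
pairwise nonpositive inner products. They also lie in an open half-space,
and hence are linearly independent. Thus every chamber is the product of a
simplicial cone and a subspace.

Fix $H\in\A$, let $s_H$ be the reflection in $H$, and choose a positive side
of $H$. For a panel $P$ of $H$, let $C^+(P)$ and $C^-(P)$ be the adjacent
chambers on the positive and negative sides. Call an axis $X\subset H$
{\em uneven} if the two angles at $X$ between $H$ and its neighbors are
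different. If $X$ is a wall of $P$, then these two angles are the dihedral
angles of $C^+(P)$ and $C^-(P)$ at $X$. They are interchanged when $P$ is
moved to the other side of $X$ in $H$. So an uneven axis has one {\em good}
side in $H$, on which $C^+(P)$ has the larger angle.

Suppose that uneven axes exist. Among the regions into which they cut $H$,
choose a region $Q$ which lies on the good side of as many of them as
possible. Then $Q$ lies on the good side of each of its walls, since
otherwise crossing that wall would increase the count. Choose a panel
$P\subset Q$ which shares a wall with $Q$. Every uneven wall of $P$ is a
wall of $Q$. So at each wall of $P$ the dihedral angle of $C^+(P)$ is at
least that of $C^-(P)$, and at one wall it is larger. Being simplicial, each
of these two chambers is the intersection of its dihedral wedges at the
walls of $P$. Hence $s_HC^-(P)$ is a proper open convex subcone of $C^+(P)$,
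which contradicts Lemma \ref{vol}.

Since $H$ was arbitrary, the hyperplanes through every axis are equally
spaced. Then (\ref{gap}) gives $k_{j-1}=k_{j+1}$ for all $j$. It follows
that $s_H$ preserves the set of hyperplanes through each axis $X\subset H$,
together with their weights. Every $H'\ne H$ contains such an axis, so $s_H$
preserves $(\A,k)$. (For this last step without weights, cf.\ \cite{EKR}.)
Therefore the vectors $\pm\alpha_H$ form a root system, and $\A$ is the set
of mirrors of its reflection group (\cite{Hu}, Sections 1.2 and 1.14).
\end{proof}

This proves (ii).

\begin{proposition}
Part (iii) of the main theorem holds.
\end{proposition}

\begin{proof}
If $(\A,k)$ is of Coxeter type, then $R=1$, and $\delta=0$ by Lemma
\ref{ends}(a). Otherwise $|R|<1$ on $\Pi$, so $U=\re\frac{1+R}{1-R}$ is a
positive harmonic function on $\Pi$. By Harnack's inequality, $sU(s)$ is
nondecreasing for $s>0$. By Lemma \ref{ends}(a), its reciprocal tends to
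$\delta/2$ as $s\to0$. Hence
$$
0<\frac{1-R(s)}{s(1+R(s))}\le\frac\delta2,\qquad s>0.
$$
This gives both $\delta>0$ and $R(s)\ge(2-\delta s)/(2+\delta s)$.
\end{proof}

The main theorem is proved. It remains to express $\Phi_*$ through Gamma
functions.

\begin{proof}[Proof of Corollary \ref{gam}]
Take all $k_H=1$. By homogeneity, $\max f=Be^{-N}$ and
$\Phi(s)=B^{-s}(e/s)^{Ns}F(s)$. So by Theorem \ref{main} and continuity, it
is enough to show that $\Phi_*$ equals
$$
E(s):=(e/s)^{Ns}\,\Gamma_\A(s).
$$
The function $E$ is holomorphic in $\Pi$, continuous and nonzero on
$\overline\Pi$, and positive for $s>0$. Since $\sum\nu_\theta=N$, Stirling's
formula shows that $E$ and $1/E$ have polynomial growth in $\overline\Pi$.
Using $\nu_{1-\theta}=\nu_\theta$, the reflection formula for $\Gamma$, and
(\ref{fact}), we get
$$
\Gamma_\A(s)\Gamma_\A(-s)
=\prod_\theta\Bigl(\frac{\sin\pi\theta}{\sin\pi(\theta+s)}\Bigr)^{\nu_\theta}
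=e^{\pi iNs}\,m(e^{2\pi is}).
$$
For $s=it$ with $t>0$ we have $|(e/s)^{Ns}|^2=e^{\pi Nt}$, and so
$|E(\pm it)|^2=M(t)$. Thus $E/\Phi_*$ and $\Phi_*/E$ have polynomial growth,
and have modulus $1$ on the imaginary axis. By the Phragm\'en-Lindel\"of
principle, $|E/\Phi_*|=1$ on $\Pi$. Both functions are positive at $s=1$, so
$E=\Phi_*$.
\end{proof}

\end{document}
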